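# No analogue of the KdV or Toda equation in semisimple Gromov–Witten theory beyond dimension one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth projective variety of dimension at least two with semisimple quantum cohomology, for example $\mathbb P^2$. We prove that its total descendant potential satisfies no algebraic differential-difference equation. It also satisfies no Hirota equation in finitely many times, even of infinite order. For an indecomposable semisimple Frobenius manifold, one Hirota equation for the ancestor potential forces the intersection matrix to be integral and positive semidefinite. Hence the Hirota equations known for simple and simple elliptic singularities have no counterpart for any other singularity.

## 1. Introduction

### Known results

The Gromov–Witten potential of a point satisfies the KdV equation [Wi, Ko], and that of $\mathbb P^1$ satisfies the Toda equation [OP]. Using Givental's vertex operators [G2], Milanov [M1] derived Hirota equations for equivariant $\mathbb P^1$. He hoped that the argument would extend to $\mathbb P^n$ and other toric manifolds.

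The method has produced Hirota equations for simple singularities [G2, GM], Fano orbifold lines [MST] and certain Hurwitz spaces [CLPS]. In 2026 it reached elliptic orbifold lines and simple elliptic singularities [M4], where the equations contain theta series of shift operators. All these examples have conformal dimension at most one. In [M3], $\mathbb P^2$ is proposed as the test case beyond that range.

Every semisimple theory has a Dubrovin–Zhang hierarchy [DZ, BPS], whose equations are a priori infinite series. The known obstructions [Al, ABDKS] concern one prescribed hierarchy, KP. To our knowledge, it was open whether the potential of $\mathbb P^2$ satisfies any equation of KdV or Toda type.

### New results

Let $X$ be a connected smooth complex projective variety with Novikov ring $\Lambda$. Assume that its big quantum cohomology is generically semisimple; convergence is not assumed. Then $H=H^*(X,\mathbb C)$ is even [HMT]. Fix a homogeneous rational basis $\phi_a$ and put $\mathbf t=\sum t_{m,a}\phi_az^m$. Let
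$$\mathcal F=\sum_g\epsilon^{2g-2}F_g(\mathbf t)\in\Lambda[[\mathbf t]]((\epsilon)),\qquad \mathcal D=e^{\mathcal F}$$
be the descendant potential. Write $Y_M\subset H[z]$ for the polynomials of degree at most $M$.

**Theorem 1.** *Suppose $\dim X\ge2$, and let $M\geq 0$.*

*(a) The series $\partial^I\mathcal F(\mathbf t+\epsilon s)$, for all multi-indices $I$ and all $s\in H[z]$, are algebraically independent over $\Lambda[[t_{m,a}:m\le M]]((\epsilon))$.*

*(b) Let $y\in Y_M$, and let $P(\partial_y)$ be an even formal power series with coefficients in $\Lambda[[\epsilon]]$. If*
$$P(\partial_y)\,\frac{\mathcal D(\mathbf t+\epsilon y)\,\mathcal D(\mathbf t-\epsilon y)}{\mathcal D(\mathbf t)^2}\Big|_{y=0}=0,$$
*then $P=0$.*

In (b), each monomial in $\epsilon$, $\mathbf t$ and the Novikov variables has a coefficient polynomial in $y$, so the expression makes sense. The Toda equation of $\mathbb P^1$ has this form, with $P=\frac12\partial_{0,\mathrm{pt}}^2-Q\cosh\partial_{0,\mathbf 1}$. Thus the point and $\mathbb P^1$ are the only varieties with semisimple quantum cohomology that satisfy an equation of either kind.

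**Corollary 2.** *If a torus acts on $X$ with equivariant parameters $\nu$, Theorem 1 holds for the equivariant potential, with $\Lambda$ replaced by $\Lambda[[\nu]]$.*

Smooth projective toric varieties have semisimple quantum cohomology [Ir]. After clearing denominators in $\nu$, Corollary 2 shows that equations of the type found in [M1] do not exist for any of them in dimension at least two.

Now take any Frobenius manifold, at a point where the canonical coordinates are distinct. Let $\Omega_{g,n}$ be its homogeneous cohomological field theory. The ancestor potential, with times rescaled by $\epsilon$, is
$$Z(y)=\exp\sum_{n\ge1,\ 2g-2+n>0}\frac{\epsilon^{2g-2+n}}{n!}\int_{\overline{\mathcal M}_{g,n}}\Omega_{g,n}\big(y(\psi_1),\dots,y(\psi_n)\big)\ \in\mathbb C[y][[\epsilon]].\tag{1}$$
For a formal power series $P$ with coefficients in $\mathbb C[[\epsilon]]$, put
$$P[Z]=P(\partial_{y^1},\dots,\partial_{y^k})\,Z(y^1)\cdots Z(y^k)\big|_{y^1=\dots=y^k=y}.$$
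Symmetrizing $P$ in its $k$ arguments does not change $P[Z]$.

**Definition.** A *Hirota equation* for $Z$ is an identity $P[Z]=0$, for some $k\geq1$, where $P$ is symmetric, nonzero, and involves only derivatives along some $Y_M$.

The vertex operator systems of [G2, GM, M1, MST, M4], expanded in the spectral parameter and in the difference of the two sets of times, are lists of such equations with $k=2$. Allowing infinite order accommodates shifts and theta series of shifts.

Let $G$ be the intersection matrix of the Frobenius manifold, defined in §2. It is the symmetrized Stokes matrix [Du, CM]. Call the Frobenius manifold *indecomposable* if the graph with edges $\{i,j\}$, $G_{ij}\neq0$, is connected.

**Theorem 3.** *If the Frobenius manifold is indecomposable and $Z$ satisfies a Hirota equation, then $G$ is a positive semidefinite integer matrix.*

For example, $\mathbb P^2$ has $G_{ij}=2+(i-j)^2$ [M3], which is indefinite.

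**Corollary 4.** *Consider an isolated hypersurface singularity that is neither simple nor simple elliptic. For any primitive form and any Morse deformation with distinct critical values, the ancestor potential satisfies no Hirota equation.*

The exceptions are exactly the singularities treated in [GM] and [M4].

These statements concern the full potential and equations with finitely many times. The Virasoro constraints involve infinitely many times, so there is no conflict with them. We do not prove a general converse to Theorem 3.

### Method

We show that a Hirota equation for $Z$ must admit formal multi-soliton solutions. Their momenta are periods, and their phase shifts are the phase factors of Givental's vertex operators [G2, M2]. Testing an equation on multi-solitons is Hirota's idea [Hi].

After analytic continuation, a phase shift behaves like $(\lambda-\mu)^{(\alpha|\alpha')}$, where $\alpha,\alpha'$ are arbitrary vanishing cycles. We prove that the soliton identities force these exponents to form a finite set of integers.

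## 2. Periods and phase shifts

### Givental's formula

Let $H$ be the tangent space at the chosen point, with $N=\dim H$ and pairing $(\,,)$. Let $U$ be multiplication by the Euler field. It has an orthonormal eigenbasis $e_i$ with distinct eigenvalues $u_i$. Let $\theta$ be the skew-symmetric grading operator; for a variety, $\theta=\frac12\dim X-\deg$, with complex degrees.

There is a unique series $R(z)=1+R_1z+\cdots$ with
$$[U,R_{l+1}]=(\theta-l)R_l.\tag{2}$$
It satisfies $R(-z)^TR(z)=1$. Write $y=\sum y_{m,i}e_iz^m$ and define
$$V^{ij}(z,w)=\sum V^{ij}_{mm'}z^mw^{m'}=\frac{\delta_{ij}-(R(-z)e_i,R(-w)e_j)}{z+w}.$$
Put $V(\partial,\partial)=\sum V^{ij}_{mm'}\partial_{m,i}\partial_{m',j}$. The Givental–Teleman theorem [G1, Te] says that, up to an invertible factor independent of $y$,
$$Z(y)=\big(e^{V(\partial,\partial)/2}Z'\big)(R^{-1}y),\qquad Z'=Z_1\cdots Z_N.\tag{3}$$
Here $Z_i$ is the series (1), in the variables $y_{m,i}$, of a rank one theory
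$$\Omega_{g,n}=c_i^{2g-2+n}\exp\Big(\sum_{l\ge1}b_{il}\kappa_l\Big),\qquad c_i\ne0.$$
It is a translate of the Witten–Kontsevich function. Hence it is a KdV tau function in the times $y_{m,i}/(2m+1)!!$ [Ko].

### Periods

The facts in this subsection are standard [Du, G2, CM]. We include proofs to fix conventions.

Fix $\lambda^\circ\notin\{u_i\}$. A *period vector* $\alpha$ is a sequence of $H$-valued germs $I^{(r)}_\alpha$ at $\lambda^\circ$, $r\in\mathbb Z$, satisfying
$$\partial_\lambda I^{(r)}=I^{(r+1)},\qquad(\lambda-U)\partial_\lambda I^{(r)}=(\theta-r-\tfrac12)I^{(r)}.\tag{4}$$
The second equation is a Fuchsian system, which we call system $r$. For $r\ll0$, each of its solutions extends to a unique period vector. So the space $\mathfrak P$ of period vectors has dimension $N$. Let $W$ be its monodromy group. Differentiation shows that
$$(\alpha|\beta)=\big(I^{(0)}_\alpha,(\lambda-U)I^{(0)}_\beta\big)$$
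is constant, hence $W$-invariant.

Near $u_i$ write $\lambda=u_i+p^2/2$. Put $\varphi_m=2p^{2m+1}/(2m+1)!!$ for $m\ge0$, and extend to all $m\in\mathbb Z$ by $\varphi_{m-1}=\partial_\lambda\varphi_m$. Then $(\lambda-u_i)\varphi_{m-1}=(m+\frac12)\varphi_m$. Together with (2), this shows that
$$I_i^{(r)}=\sum_{l\ge0}(-1)^lR_le_i\,\varphi_{l-r-1}(p)\tag{5}$$
solves (4). These series converge because the singularity is regular.

Continue $I_1,\dots,I_N$ to $\lambda^\circ$ along simple paths meeting only there. This gives $\beta_1,\dots,\beta_N\in\mathfrak P$. The branches of $I_i$ at $\lambda^\circ$ form the orbit $W\beta_i$. Define $G_{ij}=(\beta_i|\beta_j)$.

**Lemma 5.**

*(i) $G_{ii}=2$, and $W$ is generated by the reflections $\alpha\mapsto\alpha-(\alpha|\beta_i)\beta_i$.*

*(ii) For $r\gg0$, we have $I_\alpha^{(r)}=0$ whenever $(\alpha|\beta_i)=0$ for all $i$.*

*(iii) The $\beta_i$ form a basis of $\mathfrak P$.*

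*Proof.* The expansion $I_i^{(0)}=2e_i/p+O(p)$ gives $G_{ii}=2$. The residue of system $r$ at $u_i$ has rank one and trace $-r-\frac12$. So each solution is a holomorphic solution plus a multiple of $I_i^{(r)}$. The pairing of a holomorphic solution with $I_i$ is constant and odd in $p$, hence zero. This proves (i).

For $r\gg0$, all solutions of system $r$ tend to zero at infinity. A solution that is holomorphic at every $u_i$, along the chosen paths, is entire and therefore zero. This proves (ii).

Solutions $I$ and $J$ of systems $-r$ and $r$ have a constant, perfect pairing $(I,(\lambda-U)J)$. By (4) and the skew-symmetry of $\theta$, its value on $I_i^{(-r)},I_i^{(r)}$ changes sign when $r$ increases by one. So this value is $\pm2$. Thus a solution $J$ orthogonal to all $I^{(-r)}_{\beta_i}$ is holomorphic at every $u_i$, and vanishes if $r\gg0$. This proves (iii). ∎

### Momenta and phase shifts

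Define covectors $\eta_i(p)$ and $\xi_i(p)$ by
$$\eta_i(y)=\sum_m\varphi_m(p)\,y_{m,i},\qquad \xi_i(y)=\eta_i(R^{-1}y)=\sum_m\big(I_i^{(-m-1)},y_m\big).\tag{6}$$
For $\lambda=u_i+p^2/2$ and $\mu=u_j+p'^2/2$, define
$$A_{ij}(p,p')=\Big(\frac{p-p'}{p+p'}\Big)^{2\delta_{ij}}\exp V\big(\eta_i(p),\eta_j(p')\big).$$
Note that $A_{ij}(p,p')=A_{ji}(p',p)$. The next lemma is a version of the known formula for phase factors; compare [M2].

**Lemma 6.**
$$\partial_\lambda\log A_{ij}=\frac{\big(I_i^{(0)}(\lambda),(\mu-U)I_j^{(0)}(\mu)\big)}{\lambda-\mu}.$$

*Proof.* Let $\mathcal L$ send $z^aw^b$ to $\varphi_{a-1}(p)\varphi_{b-1}(p')$. Then
$$\log A_{ij}=2\delta_{ij}\log\frac{p-p'}{p+p'}+\mathcal L(zwV^{ij}).$$
Put $\mathcal E=z\partial_z+w\partial_w+u_i/z+u_j/w$. Under $\mathcal L$, the operators $\partial_\lambda+\partial_\mu$ and $\lambda\partial_\lambda+\mu\partial_\mu$ correspond to $z^{-1}+w^{-1}$ and $\mathcal E-1$.

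Put $f=R(-z)e_i$ and $g=R(-w)e_j$. By (2), $(z\partial_z+u_i/z)f=(\theta+U/z)f$, and similarly for $g$. Since $\theta$ is skew, $\mathcal E(f,g)=(z^{-1}+w^{-1})(f,Ug)$. Therefore
$$(z^{-1}+w^{-1})\,zwV^{ij}=\delta_{ij}-(f,g),\qquad(\mathcal E-1)\,zwV^{ij}=u_i\delta_{ij}-(f,Ug).$$
When $i=j$, the two operators send the logarithmic term to $-4/(pp')=-\mathcal L(1)$ and to $-u_i\mathcal L(1)$. These cancel the terms with $\delta_{ij}$, leaving
$$(\partial_\lambda+\partial_\mu)\log A_{ij}=-(I_i^{(0)},I_j^{(0)}),\qquad(\lambda\partial_\lambda+\mu\partial_\mu)\log A_{ij}=-(I_i^{(0)},UI_j^{(0)}).$$
Subtract $\mu$ times the first identity from the second. ∎

## 3. Hirota equations imply soliton identities

We use two classical facts about KdV tau functions $\mathcal T$ [Di, Hi].

First, every derivative of $\log\mathcal T$ of order at least two is a universal polynomial in $\partial_0^m\log\mathcal T$, $m\ge2$.

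Second, choose *types* $i(1),\dots,i(n)\in\{1,\dots,N\}$ and parameters $a_j,p_j$. Then
$$\sum_{J\subset\{1,\dots,n\}}\ \prod_{j\in J}a_je^{\eta_{i(j)}(p_j)(y)}\prod_{\substack{j<l\ \text{in}\ J\\ i(j)=i(l)}}\Big(\frac{p_j-p_l}{p_j+p_l}\Big)^2\tag{7}$$
is a product of $N$ KdV tau functions, one for each type. These are the multi-soliton solutions.

Give $\partial/\partial y_{m,i}$ weight $2m+1$. The next lemma says that $Z'$ is a generic product of KdV tau functions.

**Lemma 7.** *Let $\tilde P=\sum_{r,w\ge0}\epsilon^rP_{r,w}$, where $P_{r,w}$ is a polynomial of weight $w$ in $k$ sets of derivatives. Infinitely many times may occur in $\tilde P$. If $\tilde P[Z']=0$, then $P_{r,w}[\mathcal T]=0$ for all $r,w$ and every product $\mathcal T=\mathcal T_1\cdots\mathcal T_N$ of KdV tau functions.*

*Proof.* The ratio $P_{r,w}[\mathcal T]/\mathcal T^k$ is a universal polynomial $\bar P_{r,w}$ in
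$$\partial_{m,i}\log\mathcal T_i\quad(m\ge0),\qquad\partial_{0,i}^m\log\mathcal T_i\quad(m\ge2).\tag{8}$$
We show that all $\bar P_{r,w}$ vanish. Discard the terms with $\bar P_{r,w}=0$, which contribute nothing to $\tilde P[Z']$. Suppose some terms remain, and let $e$ be the least value of $3r+w$ among them.

Give $y_{m,i}$ degree $2m+1$ and $\epsilon$ degree $-3$. Since $\dim\overline{\mathcal M}_{g,n}=3g-3+n$, all monomials of $Z'$ have degree at most zero. The degree zero part $Z^0$ is obtained by setting all $b_{il}=0$. The degree $-e$ part of our equation is
$$\sum_{3r+w=e}\epsilon^rP_{r,w}[Z^0]=0.$$
So the quantities (8) for $Z^0$ are algebraically dependent over $\mathbb C[\epsilon]$.

Pass to the variables $t_{m,i}=c_i\epsilon y_{m,i}$ and take the lowest order in $\epsilon$. Different $i$ use disjoint variables. We obtain a dependence over $\mathbb C$ among the series $\partial_mF_0$ and $\partial_0^mv$, $m\ge0$. Here $F_0$ is the genus zero potential of a point and $v=\partial_0^2F_0$.

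These series are in fact independent. Put $\phi(x)=\sum t_mx^m/m!-x$. The genus zero formulas [IZ] are
$$\phi(v)=0,\qquad\partial_mF_0=\int_0^v\frac{x^m}{m!}\phi(x)\,dx.$$
Fix $b$ and restrict to $\deg\phi\le2b+1$, with $\phi$ close to $-x$. Implicit differentiation relates $\partial_0v,\dots,\partial_0^bv$ to $\phi'(v),\dots,\phi^{(b)}(v)$ by a triangular birational map.

For fixed real $v>0$, the functionals $\phi^{(m)}(v)$ and $\int_0^vx^m\phi\,dx$, $0\le m\le b$, are coordinates on the polynomials of degree at most $2b+1$. Indeed, if they all vanish, then $\phi=(v-x)^{b+1}\chi$ with $\deg\chi\le b$, and $\int_0^v(v-x)^{b+1}|\chi|^2dx=0$.

So for each small $v>0$, the quantities $\partial_0v,\dots,\partial_0^bv$ and $\partial_0F_0,\dots,\partial_bF_0$ fill an open set. Hence there is no polynomial relation, a contradiction. ∎

For a map $\sigma:\{1,\dots,n\}\to\{1,\dots,k\}$, put
$$c_\sigma=\prod_{j<l,\ \sigma(j)=\sigma(l)}A_{i(j)i(l)}(p_j,p_l),\qquad \ell_\sigma=\Big(\sum_{\sigma(j)=a}\xi_{i(j)}(p_j)\big|_{Y_M}\Big)_{a=1,\dots,k}.$$
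The components of $\ell_\sigma$ are power series without constant term. They can therefore be substituted into any formal power series on $(Y_M^*)^k$.

**Proposition 8.** *If $Z$ satisfies a Hirota equation, there is a nonzero symmetric formal power series $P_0$ on $(Y_M^*)^k$, with complex coefficients, such that for every $n$ and all types*
$$\sum_\sigma c_\sigma\,P_0(\ell_\sigma)=0\quad\text{in }\ \mathbb F=\operatorname{Frac}\mathbb C[[p_1,\dots,p_n]].\tag{9}$$

*Proof.* Let $P[Z]=0$. Divide by a power of $\epsilon$ so that $P_0=P|_{\epsilon=0}\ne0$. By (3), $\tilde P[Z']=0$, where
$$\tilde P(\eta^1,\dots,\eta^k)=e^{\frac12\sum_aV(\eta^a,\eta^a)}\,P(\eta^1\circ R^{-1},\dots,\eta^k\circ R^{-1}).$$
By Lemma 7, each weight component $P_{0,w}$ of $\tilde P|_{\epsilon=0}$ annihilates (7). Evaluate this identity at $y=0$ and take the coefficient of $a_1\cdots a_n$.

Since $\varphi_m$ has degree $2m+1$, the values of $P_{0,w}$ that occur are homogeneous of degree $w$ in the $p_j$. We may therefore sum over $w$. The diagonal terms of $V$ give the common factor $\prod_j\exp\frac12V(\eta_{i(j)}(p_j),\eta_{i(j)}(p_j))$, which we cancel. The cross terms turn the rational phase shifts into the $A_{i(j)i(l)}$. The result is (9). ∎

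## 4. The obstruction

Consider two conditions.

**(A)** For every $i$ and every nonzero $y\in H[z]$, the series $(R^{-1}y,e_i)$ is nonzero. Equivalently, $\xi_i(y)\neq0$.

**(B)** For some $i,i'$, possibly equal, the set $\{(\alpha|\alpha'):\alpha\in W\beta_i,\ \alpha'\in W\beta_{i'}\}$ is not a finite set of integers.

**Proposition 9.** *If (A) and (B) hold, then $Z$ satisfies no Hirota equation.*

*Proof.* Suppose $P_0$ is as in Proposition 8, and put $h=\dim Y_M$. We will isolate one term of (9).

Take $k$ blocks of indices $B_1,\dots,B_k$. Each block consists of $k(h+1)$ *red* indices of type $i$ and $k(h+1)$ *blue* indices of type $i'$, with $i,i'$ as in (B). Let $n$ be the total number of indices, and let $\sigma_0$ map $B_a$ to $a$.

Put $\lambda_j=u_{i(j)}+p_j^2/2$ and $\partial_j=\partial/\partial\lambda_j$. Let $\mathcal O\subset\mathbb F$ be the algebra generated by the $\lambda_j$ and the components of all $I^{(r)}_{i(j)}(\lambda_j)$. Its fraction field $L$ is stable under the $\partial_j$. It contains the components of every $\ell_\sigma$ and, by Lemma 6, every $\partial_j\log c_\sigma$.

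Since $\xi_i$ has no constant term, (A) shows that the $h$ components of $\xi_i'=\partial_\lambda\xi_i|_{Y_M}$ are linearly independent functions. So the values of $\xi_i'$ at $h$ independent variables have nonzero determinant. The same holds for $i'$.

**Step 1. A vector field fixing two sets of momenta.** Let $\sigma$ define a partition different from that of $\sigma_0$. For $j\ne l$ put
$$m_{jl}=[\sigma_0(j)=\sigma_0(l)]-[\sigma(j)=\sigma(l)]\in\{0,\pm1\}.$$
These are the exponents of the phase shifts in $c_{\sigma_0}/c_\sigma$. The *class* of $l$ is the set of indices with the same colour, the same value of $\sigma_0$ and the same value of $\sigma$ as $l$.

We claim that there are $j,l$ of different colours such that $m_{jl}\ne0$ and the class of $l$ has at least $h+1$ elements.

Suppose not, and fix $a$. Some intersection $B_a\cap\sigma^{-1}(b)$ contains $h+1$ red indices. Then $B_a$ and $\sigma^{-1}(b)$ have the same blue indices. There are at least $h+1$ of these, so the two sets also have the same red indices. Thus every $B_a$ is a fibre of $\sigma$, a contradiction.

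Choose such $j,l$, and a set $C$ of $h$ other indices in the class of $l$. There are $x_s\in L$, $s\in C$, with
$$\xi'_{i(l)}(\lambda_l)+\sum_{s\in C}x_s\,\xi'_{i(l)}(\lambda_s)=0.$$
The derivation $D=\partial_l+\sum_{s\in C}x_s\partial_s$ kills both $\ell_{\sigma_0}$ and $\ell_\sigma$. Its coefficients do not depend on $\lambda_j$, and $D(\lambda_l-\lambda_j)=1$.

**Step 2. There is no $f\in L^\times$ with**
$$Df/f=D\log(c_{\sigma_0}/c_\sigma).\tag{10}$$

Suppose there is, and write $f=f_1/f_2$ with $f_1,f_2\in\mathcal O$. By Lemma 6, (10) is an identity between rational expressions in the $\lambda_s$ and the periods. It persists under analytic continuation in each variable separately.

Continue it to a small polydisc around $(\lambda^\circ,\dots,\lambda^\circ)$. We can arrange that the periods attached to $j$ and $l$ become, in one order or the other, any prescribed $\alpha\in W\beta_i$ and $\alpha'\in W\beta_{i'}$.

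Compare residues at a generic point of the divisor $\lambda_l=\lambda_j$. The coefficients of $D$ are regular there, because they do not depend on $\lambda_j$. On the right of (10), only the pair $\{j,l\}$ contributes a pole. Lemma 6 gives
$$\operatorname{ord}f_1-\operatorname{ord}f_2=m_{jl}\,(\alpha|\alpha'),$$
where the orders of vanishing along the divisor are taken on the chosen branch.

Since $\mathfrak P$ is finite-dimensional, all branches of $f_1$ and $f_2$ lie in one finite-dimensional space of holomorphic functions on the polydisc. Functions with distinct orders of vanishing are linearly independent, so only finitely many orders occur. Hence the numbers $(\alpha|\alpha')$ form a finite set of integers, contrary to (B).

**Step 3. Separation of terms.** Let $E_\sigma\subset\mathbb F$ be the $L$-span of the elements $c_\sigma g(\ell_\sigma)$, where $g$ runs over all formal power series. By the chain rule, each $E_\sigma$ is stable under all $\partial_j$.

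Suppose $P_0(\ell_{\sigma_0})\ne0$. Since $P_0$ is symmetric, the $k!$ maps defining the partition of $\sigma_0$ contribute equal terms to (9). Hence there are $\sigma_1,\dots,\sigma_r$, defining other partitions, with
$$E_{\sigma_0}\cap(E_{\sigma_1}+\dots+E_{\sigma_r})\ne0.$$
Take $r$ minimal and put $E'=E_{\sigma_2}+\dots+E_{\sigma_r}$. The images of $E_{\sigma_0}$ and $E_{\sigma_1}$ in $\mathbb F/E'$ then have nonzero intersection.

Let $D$ be the derivation of Step 1 for $\sigma_1$. Regard all these spaces as differential modules over $(L,D)$. For $t=0,1$, the derivation $D$ kills every $g(\ell_{\sigma_t})$. So $E_{\sigma_t}$ is a sum of copies of the one-dimensional, hence simple, module $Lc_{\sigma_t}$. The same is then true of all its subquotients.

The nonzero intersection forces $Lc_{\sigma_0}\cong Lc_{\sigma_1}$. An isomorphism $c_{\sigma_0}\mapsto fc_{\sigma_1}$ gives a solution of (10), contrary to Step 2. Therefore $P_0(\ell_{\sigma_0})=0$.

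**Step 4. Conclusion.** Each block contains $h$ indices of one type, so the Jacobian of $\ell_{\sigma_0}$ has rank $kh$. Differentiating $P_0(\ell_{\sigma_0})=0$ shows that all first partial derivatives of $P_0$ vanish at $\ell_{\sigma_0}$. By induction, so do all higher derivatives. Setting $p_1=\dots=p_n=0$ gives $P_0=0$, a contradiction. ∎

### Proof of Theorem 3

By connectedness and Lemma 5(i), the span of each orbit $W\beta_i$ contains every $\beta_j$. If $\xi_i(y)=0$, analytic continuation of (6) gives $\xi_j(y)=0$ for all $j$. Then $R^{-1}y=0$, so $y=0$. Thus (A) holds.

By Proposition 9, (B) fails. So $G$ is integral. Moreover, in $\mathbb R^N/\ker G$ the images of the orbits $W\beta_i$ form a finite spanning set. Hence $W$ acts on this space through a finite group and preserves a positive definite form $\langle\,,\rangle$.

The reflection formula gives $G_{ij}=2\langle\beta_i,\beta_j\rangle/\langle\beta_j,\beta_j\rangle$. By symmetry and connectedness, all $\langle\beta_j,\beta_j\rangle$ are equal. So $G$ is positive semidefinite. ∎

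### Proof of Corollary 4

For a singularity, the $I_i$ are the periods of vanishing cycles [G2, M2]. Thus $G$ is the intersection matrix of a distinguished basis, normalized to have diagonal entries $2$. Its graph is connected [AGV]. By Arnold's classification [Ar], it is semidefinite only for simple and simple elliptic singularities. Apply Theorem 3. ∎

## 5. Quantum cohomology satisfies (A) and (B)

The Stokes matrix of a general $X$ is not known, so we verify the two conditions directly. Let $d=\dim X$, let $\omega$ be an integral ample class, and let $\rho$ be cup product with $c_1(X)$. Let $\tau$ be the formal point of $H$.

Let $K_0$ be an algebraic closure of the fraction field of $\mathbb C[[\tau]][Q^\beta]$, where $\beta$ runs over effective numerical curve classes. The substitution $Q^\beta\mapsto Q^\beta q^{\omega\cdot\beta}$ embeds $\Lambda[[\tau]]$ in $K_0[[q]]$. Let $K$ be the field of Puiseux series in $q$ over $K_0$, and put $\delta=q\partial_q$. Then
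$$\delta^bx=0\ \text{ for some }b\geq1\quad\Longrightarrow\quad x\in K_0=\ker\delta.\tag{11}$$

The field $K$ is algebraically closed, of characteristic zero and of the cardinality of the continuum. Fix an abstract isomorphism $K\cong\mathbb C$. The Gromov–Witten theory at $\tau$ then becomes a homogeneous semisimple cohomological field theory over $\mathbb C$. Its $u_i$ are distinct, being canonical coordinates at a generic point. So §§2–4 apply, and from now on $H$ has coefficients in $K$. We never require $\delta$ to be continuous.

Put $\nabla=z\partial_z-\theta+U/z$. Let $S=1+S_1z^{-1}+\cdots$ be the usual series of genus zero two-point descendants. It has coefficients in $K_0[[q]]$. Homogeneity, the divisor equation and flatness of the quantum connection give the standard identities [G1, Du]
$$\nabla\circ S=S\circ(z\partial_z-\theta+\rho/z),\qquad(z\delta-\omega\bullet)\circ S=S\circ(z\delta-\omega),\tag{12}$$
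$$\nabla(Re_i)=z^{-1}u_i\,Re_i,\qquad(z\delta-\omega\bullet)(Re_i)=-(\delta u_i)\,Re_i.\tag{13}$$
Here $\omega\bullet$ is quantum multiplication and $\omega$ alone is cup product.

**Lemma 10.** *Condition (A) holds.*

*Proof.* Suppose that $\mathcal N=\{y\in H(z):(R^{-1}y,e_i)=0\}$ is nonzero. It is a $\nabla$-stable $K(z)$-subspace.

The differential modules $K((z))Re_j$ are pairwise non-isomorphic, since the $u_j$ are distinct. So $\mathcal N$ spans $\bigoplus_{j\in J}K((z))Re_j$ for some nonempty $J$ with $i\notin J$. Its orthogonal complement for the pairing $(f(-z),g(z))$ spans the remaining summands.

Let $\pi_J$ be the coordinate projection onto the $e_j$, $j\in J$. It follows that $\Pi=R\pi_JR^{-1}$ is rational in $z$. It commutes with $\nabla$, so it has no poles at finite $z\ne0$. It is regular at $0$. Thus $\Pi$ is a polynomial.

By (13), $\Pi$ commutes with $z\delta-\omega\bullet$. By (12), the Laurent series $\Pi^0=S^{-1}\Pi S$ in $z^{-1}$ satisfies $z\delta\Pi^0=[\omega,\Pi^0]$. Since $\omega$ is nilpotent, (11) shows that $\Pi^0$ has coefficients in $K_0$. So $\Pi$ has coefficients in $K_0[[q]]$.

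Now $\Pi(0)\mathbf 1=\pi_J\mathbf 1$ is an idempotent of the quantum cohomology over $K_0[[q]]$, different from $0$ and $\mathbf 1$. But this ring is local, because modulo $q$ it is the ordinary cohomology of the connected variety $X$. This is a contradiction. ∎

**Lemma 11.** *If $d\ge2$, condition (B) holds.*

*Proof.* We first recall the expansion of periods at infinity; compare [M3]. For homogeneous $a\in H$ put
$$\tilde I_a^{(r)}=\sum_{j\ge0}\frac{\rho^ja}{j!}\,\partial_s^j\Big(\frac{\lambda^{s-j}}{\Gamma(s-j+1)}\Big)\Big|_{s=(d-1)/2-\deg a-r},\tag{14}$$
and extend linearly. These sequences satisfy (4) with $\rho$ in place of $U$.

The operator $\mathsf S=\sum_lS_l(-\partial_\lambda)^l$ is invertible on $H((\lambda^{-1/2}))[\log\lambda]$. By (12), the series $\mathsf S\tilde I^{(r)}_a$ satisfy (4). They converge because infinity is a regular singularity. By dimension, they give all period vectors.

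Suppose (B) fails. By Lemma 5(ii), for $r\gg0$ each $I_i^{(r)}$ has finitely many branches. Its singularities are regular, so it is algebraic over $K(\lambda)$.

Extend $\delta$ to $K((p))$ so that $\delta\lambda=0$, by adding $-(\delta u_i)\partial_\lambda$ to its action on coefficients. Equations (5) and (13) give
$$\delta I_i^{(r)}=-\omega\bullet\partial_\lambda I_i^{(r)}.$$
A derivation of $K(\lambda)$ extends uniquely to an algebraic extension. So the same identity holds for the Puiseux expansion of $I^{(r)}_{\beta_i}$ at infinity, with $\delta$ acting on coefficients.

By (12), the Puiseux series $\tilde I=\mathsf S^{-1}I_{\beta_i}^{(r)}$ satisfies $\delta\tilde I=-\omega\,\partial_\lambda\tilde I$. Nilpotence of $\omega$ and (11) give $\delta\tilde I=0$, so $\omega\,\partial_\lambda\tilde I=0$. The $\beta_i$ span $\mathfrak P$, and therefore
$$\omega\,\tilde I_a^{(r)}=0\qquad\text{for all }a\in H\text{ and }r\gg0.\tag{15}$$

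Take $a=\mathbf 1$. If $d$ is even, then $s\notin\mathbb Z$ in (14). The $H^2$-component of (15) is then a nonzero multiple of $\omega$, a contradiction.

If $d$ is odd, then $s$ is a negative integer, where $1/\Gamma$ has a simple zero. The $H^4$-component of (15) gives $\omega\,c_1(X)=0$. Since $d\ge3$, hard Lefschetz gives $c_1(X)=0$. But then (14) vanishes for all $a$ and $r\gg0$. This contradicts $I_i^{(r)}\ne0$. ∎

By Proposition 9, the ancestor potential $Z$ of $X$ satisfies no Hirota equation over $K$ when $d\geq2$.

## 6. Proofs of Theorem 1 and Corollary 2

Put $Z^S(x)=Z([Sx]_+)$, where $[\ ]_+$ discards negative powers of $z$. The map $x\mapsto[Sx]_+$ is an automorphism of $H[z]$ preserving each $Y_M$. So $Z^S$ also satisfies no Hirota equation.

The ancestor–descendant relation [KM; CG, Appendix 2] states that
$$\mathcal F(\tau+\epsilon x)=\mathcal F(\tau)+\epsilon^{-1}\langle\!\langle x\rangle\!\rangle_0+\tfrac12\langle\!\langle x,x\rangle\!\rangle_0+\log Z^S(x).\tag{16}$$
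The brackets are genus zero descendant correlators at $\tau$. Their coefficients lie in the maximal ideal of $\Lambda[[\tau]]$.

### Theorem 1(b)

Substitute $\mathbf t=\tau+\epsilon x$ and use (16). The equation becomes
$$P'(\partial_y)\,Z^S(x+y)Z^S(x-y)\big|_{y=0}=0,$$
where $P'$ is defined on polynomials $f$ by
$$P'(\partial_y)f\big|_{y=0}=P(\partial_y)\big(e^{\langle\!\langle y,y\rangle\!\rangle_0}f\big)\big|_{y=0}.$$
The right side converges adically in $\Lambda[[\tau,\epsilon]]$. The operation $P\mapsto P'$ preserves evenness, and it is inverted by changing the sign of the exponent.

If $P\ne0$, then $P'(\partial_{y^1}-\partial_{y^2})$ is nonzero and symmetric. It gives a Hirota equation for $Z^S$, which is impossible. ∎

### Theorem 1(a)

We first show that the series with $|I|\ge3$ are algebraically independent over $\Lambda((\epsilon))$.

By (16), a relation among them gives a nontrivial relation over $K((\epsilon))$ among the $\partial^I\log Z^S(x+s)$. These logarithmic derivatives are triangular, hence algebraically independent, rational expressions of degree zero in the symbols $\partial^IZ^S(x+s)$. Clearing denominators gives a nonzero homogeneous polynomial relation among those symbols, of some degree $k$, with coefficients in $K[[\epsilon]]$.

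The symbol $\partial^IZ^S(x+s)$ corresponds to the power series $\xi^Ie^{\xi(s)}$. These power series are linearly independent. So are their symmetrized $k$-fold tensor products. Only finitely many $I$ and $s$ occur, so the relation is a Hirota equation for $Z^S$. This is impossible.

Now suppose that distinct members $w_1,\dots,w_b$ of the full family satisfy a relation over $\Lambda[[t_{m,a}:m\le M]]((\epsilon))$. Enlarge $M$ so that their multi-indices involve only $m\le M$, and put $\partial=\partial/\partial t_{M+1,1}$.

Let $E$ be the field generated over $\operatorname{Frac}\Lambda((\epsilon))$ by the coefficients of the relation. It has finite transcendence degree $e$, and $\partial$ kills it. One member, say $w_b$, is algebraic over $E(w_1,\dots,w_{b-1})$. Differentiating its minimal polynomial shows that $\partial^rw_b$ is algebraic over $E(\partial^{r'}w_j:j<b,\ r'\le r)$.

So the elements $\partial^rw_j$ with $r\le n$ and $j\le b$ have transcendence degree at most $e+(b-1)(n+1)$ over $\operatorname{Frac}\Lambda((\epsilon))$. By the first part, this degree is at least $b(n-2)$. For large $n$ this is a contradiction. ∎

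### Corollary 2

Lift the $\phi_a$ to a $\mathbb C[\nu]$-basis of equivariant cohomology, and define times and shifts using this basis. The equivariant potential has coefficients polynomial in $\nu$ and equals $\mathcal F$ at $\nu=0$.

Given a nontrivial equation of either kind, choose a monomial in $\nu$ of least degree that occurs in its coefficients. The coefficient of this monomial in the equation is a nontrivial equation for the non-equivariant potential. This contradicts Theorem 1. ∎
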